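\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corol}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Bethe--Sommerfeld property and Cantor spectra
for three-dimensional periodic Landau operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger operator in $\R^3$ with a uniform magnetic field and a
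periodic potential, without assuming that the flux is rational. If the field is
parallel to a lattice vector, we prove that the spectrum contains a half-line for
every bounded potential. For other directions the Bethe--Sommerfeld property can
fail completely. For a generic field and a generic even potential, periodic in two
variables and independent of the third, the whole spectrum is a Cantor set. The
potential can be analytic and arbitrarily small.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Solvable models are meant to show what can happen for realistic Hamiltonians.
Br\"uning, Geyler and Pankrashkin \cite{BGP} give a good example. They reduce the
spectral problem for a planar array of quantum dots in a magnetic field to an
analytic operator family, the Krein $\mathcal Q$-function. The coupling of the dots
is chosen so that the reduced operator is the discrete magnetic Laplacian, and the
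solution of the Ten Martini Problem \cite{AJ} then gives a Cantor spectrum for
irrational flux. The question behind such models is what an irrational flux does to
the spectrum of the periodic Landau operator
\[
H(B,V)=(-i\nabla-A)^2+V,\qquad \operatorname{curl}A=B=\text{const}\ne0,
\]
where $V$ is periodic.

In the plane one expects Cantor spectra. They have been found in semiclassical
regimes \cite{HS,HP} and for quantum graphs \cite{BGP2,BHJ}. For the related
one-frequency operators on $\Z$, the recent papers \cite{GJY1,GJY2} cover large
classes of analytic potentials at all irrational frequencies.

In three dimensions the known results point the other way. The free motion along
the field makes the spectrum of $H(B,0)$ a half-line. It is then natural to expect
the \emph{Bethe--Sommerfeld property}: the spectrum of $H(B,V)$ has only finitely
many gaps. Without a field this is a theorem \cite{Sk,HM,Pa}, and it remains true
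for periodic vector potentials \cite{PS}. For a uniform field it was studied by
Geyler, Margulis and Chuchaev \cite{GMC} and proved by Elton \cite{El}, in both
cases for rational flux. Rationality means that all three fluxes through the faces
of the cell are rational multiples of $2\pi$. In particular, it forces $B$ to be
parallel to a lattice vector. Physicists have predicted and computed gaps in strong
tilted fields \cite{Ha,KA,BDG}, but we know of no theorem which decides the
Bethe--Sommerfeld property for irrational flux.

We show that the answer depends on the direction of the field.
\begin{itemize}
\item If $B$ is parallel to a lattice vector, then the spectrum contains a
half-line, whatever the flux and the bounded periodic potential are
(Theorem~\ref{thmA}).
\item In general the property fails. Let $V=V(x_1,x_2)$ be even and
$\Z^2$-periodic, as for an array of parallel quantum wires. For a residual set of
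pairs $(B,V)$, the spectrum of $H(B,V)$ in $L^2(\R^3)$ is a Cantor set
(Theorem~\ref{thmB}). Thus the gaps are dense at all energies, however high.
\end{itemize}
The second result has a simple heuristic explanation. At each energy only finitely
many Landau channels propagate along the field. In an irrational direction each
channel sees a quasiperiodic potential and should have a dense set of gaps, and
finitely many dense open sets intersect. The difficulty is that the channels are
coupled and that their number grows with the energy. Our proof does not separate
them and uses no smallness assumption.

Several ingredients come from earlier work. Detecting band overlap through a Fourier
coefficient of the counting function goes back to \cite{DT,HM}. The use of periodic
approximations in a category argument is due to Bellissard and Simon \cite{BS}. Our
averaged determinants are Ronkin functions \cite{PR}, and Lemma~\ref{dominant}
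combines the dominant term criterion for amoebas \cite{Pu} with the idea behind
Avila's quantization of the acceleration \cite{Av1}. The regularizing effect of
averaging over the energy was exploited in \cite{Av2}.

Section~\ref{s1} treats fields along a lattice direction. In Section~\ref{s2} we
follow the principle of \cite{BGP} and replace the spectral problem by an analytic
family, here a family of determinants. Section~\ref{s3} contains the proof of the
Cantor structure. Its last remark lists what we do not prove.

\section{Fields along a lattice direction}\label{s1}

\subsection{Problem setting and notation}

Throughout this section
\begin{itemize}
\item $\Gamma\subset\R^3$ is a lattice with cell $\Omega$, $B=(0,0,b)$ with $b>0$,
$A=\frac b2(-x_2,x_1,0)$, and $(0,0,\ell)\in\Gamma$ for some $\ell>0$;
\item $V$ is real, bounded and $\Gamma$-periodic, with mean value zero;
\item $\Pi=-i\nabla-A$, $H_0=\Pi^2$, $H=H_0+V$, and $E_n=b(2n+1)$ for $n\ge0$;
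\item $\cM$ is the algebra of bounded operators commuting with the magnetic
translations by $\Gamma$, $\tau(X)=|\Omega|^{-1}\Tr(\chi_\Omega X\chi_\Omega)$ is
its trace per unit volume, and $\|X\|_2^2=\tau(X^*X)$;
\item $T=\exp(i\ell\Pi_3)$ is the translation by $(0,0,\ell)$;
\item $P$ and $P_0$ are the spectral projections of $H$ and $H_0$ for
$(-\infty,E)$. Both have finite trace.
\end{itemize}
Since $(0,0,\ell)$ is parallel to $B$, the operator $T$ commutes with all magnetic
translations. Hence it belongs to the center of $\cM$.

The operators $\Pi_1,\Pi_2$ generate a harmonic oscillator with eigenvalues $E_n$,
eigenvectors $\varphi_n$ and annihilation operator $a$. For the displacement
$D(\alpha)=\exp(\alpha a^*-\bar\alpha a)$ one has the classical formula
\begin{equation}\label{laguerre}
\langle\varphi_n|D(\alpha)\varphi_n\rangle=e^{-|\alpha|^2/2}L_n(|\alpha|^2),
\end{equation}
where $L_n$ is the Laguerre polynomial. If $X$ acts as an operator $X(k)$ in the
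oscillator space for each value $k$ of $\Pi_3$, then
\begin{equation}\label{trace}
\tau(X)=\frac b{4\pi^2}\int_\R\Tr X(k)\,dk .
\end{equation}
In particular,
\begin{equation}\label{window}
\tau\big(\chi_{[\lambda-\delta,\lambda+\delta]}(H_0)\big)\le
C\big(\delta\sqrt{|\lambda|}+1\big),\qquad 0<\delta\le1 .
\end{equation}
The kernel of a function of $H_0$ is constant on the diagonal. Therefore, for
bounded periodic $W$,
\begin{equation}\label{mean}
\|Wf(H_0)\|_2^2=\|f(H_0)\|_2^2\;|\Omega|^{-1}\int_\Omega|W|^2\,dx .
\end{equation}

\subsection{Twisted traces}

\begin{lem}\label{twist}
If $E\notin\spec H$, then $\tau(T^mP)=0$ for all integers $m\ne0$.
\end{lem}

\begin{proof}
The maps $\alpha_t(X)=e^{-itx_3}Xe^{itx_3}$ preserve $\cM$ and $\tau$, and
$\alpha_t(T)=e^{it\ell}T$. The family $\alpha_t(H)=H+2t\Pi_3+t^2$ is continuous in
the norm resolvent sense. Hence $\|\alpha_t(P)-P\|<1$ for small $t$, and the two
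projections are unitarily equivalent in $\cM$. As $T$ is central,
\[
\tau(T^mP)=e^{imt\ell}\tau\big(T^m\alpha_t(P)\big)=e^{imt\ell}\tau(T^mP)
\]
for all small $t$.
\end{proof}

\begin{lem}\label{free}
For fixed $m\ge1$ and $E\to+\infty$,
\[
\tau(T^mP_0)=-\frac{\sqrt E\,\cos(m\ell\sqrt E)}{2\pi^2m^2\ell^2}+O(\log E).
\]
\end{lem}

\begin{proof}
Put $f(u)=\sin(m\ell\sqrt u)$. By \eqref{trace}, the trace is
\[
\frac b{2\pi^2m\ell}\sum_{E_n<E}f(E-E_n).
\]
The function $f$ is bounded and $f''(u)=O(1/u)$ for $u\ge1$. By the midpoint rule,
the sum equals $(2b)^{-1}\int_0^Ef(u)\,du+O(\log E)$. The integral is
$-2(m\ell)^{-1}\sqrt E\cos(m\ell\sqrt E)+O(1)$.
\end{proof}

\subsection{Comparison of spectral projections}

\begin{lem}\label{weak}
Fix $M>0$ and a continuous function $f$ vanishing at infinity, and put
$Q=\chi_{[-M,M]}(H_0-E)$. Then, as $E\to+\infty$,
\[
\big\|\big(f(H-E)-f(H_0-E)\big)Q\big\|_2=o(E^{1/4}).
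\]
\end{lem}

\begin{proof}
By \eqref{window}, $\|Q\|_2=O(E^{1/4})$. By uniform approximation it is thus enough
to consider $f(\lambda)=(\lambda-w)^{-1}$ with $w\notin\R$. Let $G$ and $G_0$ be the
resolvents of $H$ and $H_0$ at $E+w$. Since $G-G_0=-(1-GV)G_0VG_0$, it suffices to
show that
\[
\|G_0VQ\|_2^2=o(\sqrt E).
\]
By \eqref{mean} we may approximate $V$ in $L^2(\Omega)$ by trigonometric
polynomials. So let $V=e^{iK\cdot x}$ with $K\ne0$.

Conjugation by $V$ replaces $\Pi$ with $\Pi+K$. This is a shift of $k$ by $K_3$,
together with a displacement $D(\alpha)$, where $\alpha=0$ only if $K_1=K_2=0$. Put
$p_{nn'}=|\langle\varphi_{n'}|D(\alpha)\varphi_n\rangle|^2$. By \eqref{trace},
\begin{equation}\label{pair}
\|G_0VQ\|_2^2=\frac b{4\pi^2}\sum_n\int\limits_{|E_n+k^2-E|\le M}
\sum_{n'}\frac{p_{nn'}}{|E_{n'}+(k+K_3)^2-E-w|^2}\,dk .
\end{equation}

If $\alpha=0$, then $n'=n$, $K_3\ne0$, and the integrand is $O((1+k^2)^{-1})$. For
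each $k$ only a bounded number of indices $n$ contribute. So \eqref{pair} is $O(1)$.

If $\alpha\ne0$, the inner sum is at most $C\sup_{n'}p_{nn'}$. By \eqref{laguerre},
\[
\Big|\sum_{n'}p_{nn'}e^{itn'}\Big|
=\big|\langle\varphi_n|D(-\alpha)D(e^{it}\alpha)\varphi_n\rangle\big|
=e^{-u/2}|L_n(u)|,\qquad u=|\alpha|^2|e^{it}-1|^2 .
\]
This is at most $1$. For $u>0$ it tends to $0$ as $n\to\infty$, by Fej\'er's
asymptotic formula \cite[Theorem 8.22.1]{Sz}. Fourier inversion and dominated
convergence give $\sup_{n'}p_{nn'}\to0$. Each fixed $n$ contributes $O(1)$ to
\eqref{pair}, and the total measure of integration is $O(\sqrt E)$. Hence
\eqref{pair} is $o(\sqrt E)$.
\end{proof}

\begin{prop}\label{close}
One has $\|P-P_0\|_2^2=o(\sqrt E)$ as $E\to+\infty$.
\end{prop}

\begin{proof}
We have $\|P-P_0\|_2^2=\|(1-P)P_0\|_2^2+\|P(1-P_0)\|_2^2$. Fix $0<\delta<1<M$, and
split $P_0$ and $1-P_0$ into spectral projections of $H_0$ according to the size of
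$|H_0-E|$. The contributions of the pieces add up.

By \eqref{window}, the region $|H_0-E|<\delta$ contributes at most
$C(\delta\sqrt E+1)$.

Let $Q_-=\chi_{[-M,-\delta]}(H_0-E)$. Choose $f\in C_c(\R)$ equal to $1$ on
$[-M,-\delta]$ and to $0$ on $[0,\infty)$. Then
\[
(1-P)Q_-=(1-P)\big(f(H_0-E)-f(H-E)\big)Q_- ,
\]
which contributes $o(\sqrt E)$ by Lemma~\ref{weak}. The region
$\delta\le H_0-E\le M$ is handled in the same way.

Finally, let $Q$ be the spectral projection of $H_0$ for an interval of length one
lying below $E$, at distance $d\ge M$. The operator $X=(1-P)Q$ satisfies
$HX-XH_0=(1-P)VQ$. Left multiplication by $H$ and right multiplication by $H_0$ are
commuting self-adjoint operators in $L^2(\cM,\tau)$. On the joint spectral support
of $X$ their difference is at least $d$. Hence $d\|X\|_2\le\|V\|_\infty\|Q\|_2$. The
same bound holds for $PQ$ when the interval lies above $E$. By \eqref{window}, all
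these intervals together contribute at most $C(\sqrt E/M+1)$.

Thus $\limsup E^{-1/2}\|P-P_0\|_2^2\le C(\delta+1/M)$, where $\delta$ and $M$ are
arbitrary.
\end{proof}

We can now state the result of this section.

\begin{thm}\label{thmA}
Let $V$ be real, bounded and periodic with respect to a lattice
$\Gamma\subset\R^3$. If $B\ne0$ is parallel to a non-zero vector of $\Gamma$, then
$\spec H(B,V)$ contains a half-line $[E_*,+\infty)$.
\end{thm}

\begin{proof}
After a rotation and a shift of the energy we are in the above setting. As $T$ is
central,
\[
\tau(T^mP)-\tau(T^mP_0)=\tau\big(T^mP(1-P_0)P\big)-\tau\big(T^mP_0(1-P)P_0\big).
\]
The modulus of the right-hand side is at most $\|P-P_0\|_2^2$. Suppose that
$E\to+\infty$ along a sequence outside $\spec H$. Lemmas~\ref{twist} and \ref{free}
and Proposition~\ref{close} give $\cos(m\ell\sqrt E)\to0$ for both $m=1$ and $m=2$.
This contradicts the identity $\cos2x=2\cos^2x-1$.
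\end{proof}

\section{Reduction to an analytic family of determinants}\label{s2}

\subsection{Problem setting and notation}\label{setting}

From now on
\begin{itemize}
\item $\cV$ is a real Banach space of even $\Z^2$-periodic functions on $\R^2$. It
is continuously embedded in $C(\R^2/\Z^2)$ and contains $\cos(2\pi m\cdot x)$ for
all $m\in\Z^2$. Examples are the even functions of class $C^r$, $r\ge0$, and those
with a bounded holomorphic extension to a fixed complex strip;
\item $V\in\cV$ is viewed as a function on $\R^3$ independent of $x_3$;
\item $B\in\R^3$ has $B_1\ne0$, and $\theta=B_2/B_1$;
\item the point $(B,V)$ is called \emph{rational}, with \emph{denominator} $q$, if
$\theta=p/q$ in lowest terms;
\item $s=x_1$, $y=x_2-\theta x_1$, $D_s=-i\partial_s$, $D_y=-i\partial_y$, and
$\Lambda=D_s^2+D_y^2+y^2+1$.
\end{itemize}
For $\zeta\in\C^2$ put
\[
K(\zeta)=\big(D_s-\theta D_y+B_3(y-\zeta_2)+2\pi\zeta_1\big)^2+D_y^2
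+B_1^2(y-\zeta_2)^2 .
\]
For $\omega\in\R$ and $\eta\in\R^2$ define in $L^2(\R^2)$
\[
h_\omega(\eta)=K(i\eta)+V(s,y+\omega+\theta s).
\]
Take the gauge $A=(-B_3y,0,B_1y)$ and perform the Fourier transform in $x_3$, with
dual variable $B_1\omega$. After a shift of $y$ and a gauge transformation in $s$,
one obtains
\begin{equation}\label{direct}
H(B,V)\simeq\int_\R^\oplus h_\omega(0)\,d\omega .
\end{equation}

The three operators $D_s-\theta D_y+B_3y$, $D_y$ and $-B_1y$ obey the commutation
relations of the kinetic momenta in the field $B$. Their component along $B$ is
$B_1D_s/|B|$. Hence
\begin{equation}\label{landau}
K(0)=|B|(2N+1)+\big(B_1D_s/|B|\big)^2,
\end{equation}
where $N$ is the number operator of an oscillator. The operators $D_y$ and $y$ are
linear combinations of its ladder operators and of $D_s$. Consequently $K(0)$ and
$\Lambda$ have the same domain and equivalent graph norms, locally uniformly in $B$.
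The difference $h_\omega(\eta)-K(0)$ is of first order in $D_s,D_y,y$, so it has
relative bound zero. Note also that $h_\omega(\eta)^*=h_\omega(-\eta)$.

We fix a bounded open interval $I$ of energies and a small open set $\cU$ of points
$(B,V)$. If $\cU$ is small enough, there is $c>0$ such that $K(i\eta)+c$ and
$h_\omega(\eta)+c$ are invertible and
\begin{equation}\label{elliptic}
\|\Lambda(K(i\eta)+c)^{-1}\|+\|\Lambda(h_\omega(\eta)+c)^{-1}\|\le C
\end{equation}
for $(B,V)\in\cU$, all $\omega$, and $|\eta_1|,|\eta_2|\le3$. Below, $E\in I$ and
$\eta$ stays in this square.

\subsection{Regular points}

\begin{defin}
We call $\eta$ \emph{regular} for $(B,V,E)$ if the operators $h_\omega(\eta)-E$ have
inverses which are bounded uniformly in $\omega$.
\end{defin}

\begin{lem}\label{open}
Regularity is an open condition in $(B,V,E,\eta)$, and the bound for the inverses is
locally uniform.
\end{lem}

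\begin{proof}
At a regular point, $\|\Lambda v\|\le C\|(h_\omega(\eta)-E)v\|$ for all $\omega$ and
$v$. Mark nearby data with a prime. Take real smooth functions
$\chi_j(s)=\chi(s/L-j)$, $j\in\Z$, with $\sum\chi_j^2=1$ and
$\operatorname{supp}\chi\subset[-1,1]$. On the support of $\chi_j$,
\[
V'(s,y+\omega+\theta's)\quad\text{is close to}\quad V(s,y+\omega_j+\theta s),
\qquad \omega_j=\omega+(\theta'-\theta)jL .
\]
The error is uniform in $j$ and $\omega$, and for fixed $L$ it tends to zero as the
primed data approach the unprimed ones. The operator $K'(i\eta')-K(i\eta)$ is small
relative to $\Lambda$. Thus
\[
\|\Lambda\chi_ju\|\le2C\|(h'_\omega(\eta')-E')\chi_ju\| .
\]
The commutators of $\chi_j$ with $\Lambda$ and with $h'_\omega(\eta')$ are of first
order. Their coefficients are $O(1/L)$ and vanish outside the support of $\chi_j$.
Squaring and summing over $j$, we get
\[
\|\Lambda u\|^2\le C'\|(h'_\omega(\eta')-E')u\|^2+C'L^{-2}\|\Lambda u\|^2
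\]
with $C'$ independent of $L$. For large $L$ the last term is absorbed. The same
argument applies to the adjoint operators.
\end{proof}

The family $h_\omega(0)$ is continuous in $\omega$ in the strong resolvent sense.
By \eqref{direct}, it follows that
\begin{equation}\label{specreg}
E\notin\spec H(B,V)\quad\Longleftrightarrow\quad\eta=0\text{ is regular.}
\end{equation}
The translation $s\mapsto s+1$ shows that $h_\omega(\eta)$ and
$h_{\omega+\theta}(\eta)$ are unitarily equivalent, and
$h_{\omega+1}(\eta)=h_\omega(\eta)$. Hence
\begin{equation}\label{minimal}
\spec H(B,V)=\spec h_0(0)\qquad\text{if }\theta\text{ is irrational.}
\end{equation}

\subsection{Determinants at rational points}

Let $(B,V)\in\cU$ be rational with denominator $q$. On the cylinder
$(\R/q\Z)\times\R$ consider
\[
h^q(\zeta)=K(\zeta)+V(s,y+\theta s),\qquad G(\zeta)=(h^q(\zeta)+c)^{-1}.
\]
For $\zeta=\xi+i\eta$, a shift of $y$ identifies $h^q(\zeta)$ with the Floquet fiber
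of $h_{\xi_2}(\eta)$ at the quasimomentum $2\pi\xi_1$. The bound \eqref{elliptic}
holds on the fibers as well. Summing over the eigenvalues of $\Lambda$ on a fiber,
we obtain
\begin{equation}\label{HS}
\Tr G(\zeta)^*G(\zeta)\le Cq .
\end{equation}
We use the regularized determinant (see \cite[Chapter 9]{Si}) and put
\[
F(\zeta,E)={\det}_2\big(1-(E+c)G(\zeta)\big).
\]
This function has the following properties.
\begin{itemize}
\item It is holomorphic, and it vanishes exactly when $E$ is an eigenvalue of
$h^q(\zeta)$.
\item It satisfies $|F|\le e^{C_0q}$, where $C_0$ depends only on $\cU$, $I$ and
$c$. This follows from \eqref{HS} and $|{\det}_2(1-Z)|\le\exp(\frac12\Tr Z^*Z)$.
\item It has period $1/q$ in $\zeta_1$ and in $\zeta_2$. For $\zeta_1$, conjugate by
$e^{2\pi is/q}$. For $\zeta_2$, use the lattice translations, which shift $y$ by the
elements of $\Z+\theta\Z=q^{-1}\Z$.
\item It is even in $\zeta$. Indeed, $V$ is even, so the reflection
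$(s,y)\mapsto(-s,-y)$ takes $h^q(\zeta)$ to $h^q(-\zeta)$.
\end{itemize}
By Floquet theory, $\eta$ is regular if and only if $F(\xi+i\eta,E)\ne0$ for all
$\xi\in\R^2$.

Define
\[
R(\eta,E)=\frac1q\int_{[0,1]^2}\log|F(\xi+i\eta,E)|\,d\xi .
\]
Since $\log|F|$ is plurisubharmonic, $R$ is convex in $\eta$. It is also even. Near
a regular point $\eta$ it is affine, and by the argument principle its gradient is
$2\pi\nu$ with $\nu\in\Z^2$. We call $\nu$ the \emph{order} of $\eta$.

The function $R$ is defined only at rational points. The next lemma allows us to
compare points with different denominators.

\begin{lem}\label{cont}
\begin{itemize}
\item[(1)] Near any regular $(B,V,E,\eta)$, the function $R$ is the restriction to
rational points of a continuous function of $(B,V,E,\eta)$. In particular, the order
is locally constant.
\item[(2)] For $\phi\in C_c(I)$, the integral $\int\phi(E)R(0,E)\,dE$ is the
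restriction to rational points of a continuous function on $\cU$.
\end{itemize}
\end{lem}

\begin{proof}
Let $G_\omega=(h_\omega(\eta)+c)^{-1}$, and let $\chi$ be the indicator of the strip
$0\le s<1$. For a product $w(G)$ of at least two factors $G$ or $G^*$, put
\[
\langle w\rangle=\int_0^1\Tr\big(\chi\,w(G_\omega)\,\chi\big)\,d\omega .
\]
This makes sense for all $\theta$, and we claim that it is continuous in
$(B,V,\eta)$. The operator $\chi\Lambda^{-1}$ is Hilbert--Schmidt,
$\Lambda(K(i\eta)+c)^{-1}$ is norm continuous, and multiplication by
$V(s,y+\omega+\theta s)$ is strongly continuous. So $G_\omega$ and $G_\omega^*$ are
strongly continuous. By the resolvent identity, $\chi G_\omega$ and
$\chi G_\omega^*$ are continuous in the Hilbert--Schmidt norm. This proves the
claim.

At a rational point, the Floquet decomposition and the covariance under
$s\mapsto s+1$ give
\begin{equation}\label{words}
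\langle w\rangle=\frac1q\int_{[0,1]^2}\Tr w\big(G(\xi+i\eta)\big)\,d\xi .
\end{equation}

(1) Put $Z=(E+c)G$ and $Y=(1-Z)^*(1-Z)-1$. Then
\[
2\log|F|=\Tr Y^2g(Y)+\Tr Z^*Z,\qquad g(u)=u^{-2}\big(\log(1+u)-u\big).
\]
By Lemma~\ref{open}, near a regular point the spectrum of $Y$ stays in a fixed
compact subset of $(-1,\infty)$. Approximate $g$ uniformly on this set by
polynomials. By \eqref{HS} and \eqref{words}, $R$ is a uniform limit of linear
combinations of the functions $\langle w\rangle$, with coefficients polynomial in
$E$. This gives the continuity. The order is an integer vector which is determined
by the values of $R$ at three nearby points $\eta$. Hence it is locally constant.

(2) For real $\zeta$ the operator $G$ is self-adjoint and positive. We have
$\int\phi\log|F|\,dE=\Tr G^2\psi(G)$, where
\[
\psi(u)=u^{-2}\int\phi(E)\big(\log|1-(E+c)u|+(E+c)u\big)\,dE .
\]
The function $\psi$ is continuous on $[0,\infty)$, so the same approximation
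applies.
\end{proof}

From now on we restrict $R$ to a line of irrational slope. Put
\[
\mathbf e=(1,\sqrt2),\qquad \rho(t)=R(t\mathbf e,E),\qquad |t|\le1 .
\]
The function $\rho$ is even and convex, hence non-decreasing on $[0,1]$.

\begin{lem}\label{dominant}
For every $C_1>0$ there is a finite set $\cN\subset\Z^2$ with the following
property. For each $\kappa\in(0,1)$ there is $q_0$ such that, if $q\ge q_0$ and
$\rho(0)\ge-C_1$, then $t\mathbf e$ is regular with order in $\cN$ for some
$t\in(0,\kappa)$.
\end{lem}

\begin{proof}
Expand $F=\sum_\nu f_\nu e^{-2\pi iq\nu\cdot\zeta}$. On the torus
$\Im\zeta=t\mathbf e$, the $\nu$-th term has modulus
\[
m_\nu(t)=|f_\nu|e^{2\pi qt\,\nu\cdot\mathbf e}.
\]
The bound on $F$ for $|\eta_j|\le3$ gives $m_\nu(t)\le\exp\big(q(C_0-2\pi|\nu|_1)\big)$
for $0\le t\le1$. So we can choose a finite set $\cN$, with $n$ elements say,
depending only on $C_0$ and $C_1$, such that
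\[
\sum_{\nu\notin\cN}m_\nu(t)\le e^{-(C_1+1)q}.
\]
On the other hand, $\rho(t)\ge\rho(0)\ge-C_1$ implies $\sum_\nu m_\nu(t)\ge e^{-C_1q}$.
Hence the largest term with $\nu\in\cN$ is at least $e^{-C_1q}/(2n)$.

The numbers $\nu\cdot\mathbf e$, $\nu\in\cN$, are distinct. Thus the ratio of two
non-zero terms with indices in $\cN$ lies between $1/(4n)$ and $4n$ only for $t$ in
an interval of length $O(1/q)$. For large $q$, some $t\in(0,\kappa)$ avoids all
these intervals. For this $t$, the largest term is at least twice the sum of all the
others. Then $F$ has no zeros on the torus, and the order is the index of the
largest term.
\end{proof}

\section{Cantor spectra}\label{s3}

\subsection{Simple eigenvalues}

\begin{lem}\label{simple}
Fix the direction of $B$ so that $\theta=p/q$. For all values of $|B|$ outside a
countable set, there is a dense set of $V\in\cV$ such that
\begin{itemize}
\item[(1)] all eigenvalues of $h^q(0)$ are simple;
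\item[(2)] $\spec H(B,V)$ has no isolated points.
\end{itemize}
\end{lem}

\begin{proof}
For $V=0$, by \eqref{landau}, the eigenvalues of $h^q(0)$ are
\[
|B|(2n+1)+(B_1/|B|)^2k^2,\qquad n\ge0,\quad k\in(2\pi/q)\Z .
\]
The ratio $B_1/|B|$ is fixed. If $|B|$ avoids a countable set, the only coincidences
are those between $(n,k)$ and $(n,-k)$. We can also choose $\xi=(\xi_1,0)$ so that,
for $V=0$, the spectra of $h^q(0)$ and $h^q(\xi)$ are disjoint.

The eigenfunctions are $\psi_{n,k}=q^{-1/2}e^{iks}\varphi_{n,k}(y)$. For fixed $n$,
the functions $\varphi_{n,k}$ are displacements of one oscillator eigenfunction. Let
$k\ne0$. Choose $m\in\Z^2$ with $2\pi(m_1+\theta m_2)=2k$. This is possible with
$|m_2|$ arbitrarily large. For $W=\cos(2\pi m\cdot x)$ we have
\[
\langle\psi_{n,k}|W\psi_{n,-k}\rangle
=\tfrac12\langle\varphi_{n,k}|e^{2\pi im_2y}\varphi_{n,-k}\rangle .
\]
By \eqref{laguerre}, the modulus of this number is $\frac12e^{-u/2}|L_n(u)|$, where
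$u\to\infty$ as $|m_2|\to\infty$. So it is non-zero for large $|m_2|$. Thus each of
the countably many functionals $W\mapsto\langle\psi_{n,k}|W\psi_{n,-k}\rangle$ is
non-trivial on $\cV$. By Baire's theorem, some $W_*\in\cV$ is annihilated by none of
them.

Along any line in $\cV$, the eigenvalues of $h^q(0)$ and $h^q(\xi)$ can be labelled
by real-analytic functions on $\R$ \cite[Theorem VII.3.9]{Ka}. Two such functions
either are identical or agree only on a countable set. On the line $\R W_*$, each
double eigenvalue of $h^q(0)$ at $V=0$ splits in the first order. Hence there is
$V_1\in\R W_*$ for which $h^q(0)$ has simple spectrum, disjoint from that of
$h^q(\xi)$. On any line through $V_1$, these two properties then hold outside a
countable set. So they hold on a dense subset of $\cV$.

Finally, $\spec H(B,V)$ is the union of the ranges of the band functions of $h^q$.
These functions are continuous, and none of them is constant, because the spectra of
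two fibers are disjoint. This gives (2).
\end{proof}

\subsection{Absence of intervals}

\begin{prop}\label{key}
Let $I$ be a non-empty bounded open interval. There is no non-empty open set of
points $(B,V)$ on which $I\subset\spec H(B,V)$.
\end{prop}

\begin{proof}
Suppose that $\cU$ is such a set. We shrink it so that Subsection~\ref{setting}
applies. When $t\mathbf e$ is regular, we denote by
\[
a(t)=\rho(t)-t\rho'(t)
\]
the intercept of the tangent to $\rho$ at $t$. By convexity, $a(t)\le\rho(0)$, and
$a$ is non-increasing in $t>0$.

\emph{Step 1. A regular point of minimal slope.} Apply Lemma~\ref{cont}(2) with
$\phi\ge0$ and $\int\phi=1$ along a convergent sequence of rational points whose
denominators tend to infinity. We obtain a constant $C_1>0$, and points of $\cU$
with arbitrarily large denominators, such that $\rho(0)\ge-C_1+1$ for some $E\in I$.
Take the set $\cN$ of Lemma~\ref{dominant} for this $C_1$.

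Call $(B,V,E,t)$ \emph{admissible} if
\begin{itemize}
\item $(B,V)\in\cU$ is rational, $E\in I$, and $0<t<1$;
\item $t\mathbf e$ is regular, and its order $\nu$ belongs to $\cN$;
\item $a(t)>-C_1$.
\end{itemize}
Admissible data exist. Indeed, $a(t)\ge\rho(0)-2\pi t\,\nu\cdot\mathbf e$, so it
suffices to use Lemma~\ref{dominant} with a small $\kappa$. Since $\cN$ is finite,
we can choose admissible data for which the slope
\[
\sigma=\rho'(t)=2\pi\nu\cdot\mathbf e\ge0
\]
is minimal. We keep this $t$ fixed. By Lemmas~\ref{open} and \ref{cont}(1), there is
a neighborhood $\cU'\times J\subset\cU\times I$ of $(B,V,E)$, with $J$ an interval,
in which $t\mathbf e$ stays regular. All rational points in it are admissible, with
the same slope $\sigma$.

\emph{Step 2. The function $\rho$ is affine on $[0,t]$.} At the rational points of
$\cU'\times J$ put
\[
u=\rho(0)-a(t)=\int_0^t\big(\sigma-\rho'(t')\big)\,dt'\ge0 .
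\]
Choose $\phi\in C_c(J)$ with $\phi\ge0$ and $\int\phi=1$, positive on an open
interval $J'\subset J$. By Lemma~\ref{cont}, $\int\phi u\,dE$ is the restriction of
a continuous function on $\cU'$.

Suppose that this function is positive somewhere. Then $\sigma>0$. Moreover, there
is $\varepsilon>0$ such that $u\ge2\varepsilon$ at some $E\in J$, for rational
points of $\cU'$ with arbitrarily large denominators. If $\rho'(t')=\sigma$ for some
$t'\le t$, then $u\le\sigma t'$. Hence $\varepsilon/\sigma<t$, and
\[
\rho'(t')<\sigma\qquad\text{for }0<t'<\varepsilon/\sigma .
\]
Also $\rho(0)\ge a(t)>-C_1$. For a large denominator, Lemma~\ref{dominant} provides
$t'\in(0,\varepsilon/\sigma)$ such that $t'\mathbf e$ is regular with order in
$\cN$. As $a(t')\ge a(t)>-C_1$, these data are admissible, and their slope is
smaller than $\sigma$. This contradicts the minimality.

Thus, at every rational point of $\cU'$, we have $u=0$ for almost all $E\in J'$. For
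these energies $\rho$ is affine on $[0,t]$.

\emph{Step 3. A strip without zeros.} Take a rational point of $\cU'$ and an energy
as in Step~2. The function
\[
\lambda\mapsto\int_{[0,1]^2}\log|F(\xi+\lambda\mathbf e,E)|\,d\xi=q\rho(\Im\lambda)
\]
is harmonic in the strip $0<\Im\lambda<t$. Up to the factor $2\pi$, its Laplacian is
the average over $\xi$ of the counting measures of the zeros of
$\lambda\mapsto F(\xi+\lambda\mathbf e,E)$. So for almost all $\xi$ there are no
zeros in the strip.

For no $\xi\in\R^2$ and no $E\in J$ does $F(\xi+\lambda\mathbf e,E)$ vanish
identically in $\lambda$, because $t\mathbf e$ is regular. Hurwitz's theorem
therefore allows us to pass to the limit in $\xi$ and $E$. We obtain
\begin{equation}\label{nozero}
F(\lambda\mathbf e,E)\ne0\qquad\text{for }0<\Im\lambda<t,\ E\in J',
\end{equation}
at every rational point of $\cU'$.

\emph{Step 4. The contradiction.} Take a point of $\cU'$ with irrational $\theta$,
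and let $E_*$ be the midpoint of $J'$. By our assumption and \eqref{minimal},
$E_*\in\spec h_0(0)$. So there is $v\in C_c^\infty(\R^2)$ with
\[
\|(h_0(0)-E_*)v\|<\tfrac12|J'|\,\|v\| .
\]
This inequality persists at all nearby points $(B,V)$. At a nearby rational point
with a large denominator, $v$ can be viewed as a function on the cylinder. Then
$h^q(0)$ has an eigenvalue $E_0\in J'$. By Lemma~\ref{simple}, we can choose the
rational point in $\cU'$ so that this eigenvalue is simple.

For small complex $\lambda$, the operator $h^q(\lambda\mathbf e)$ has exactly one
eigenvalue $E(\lambda)$ near $E_0$. The function $E(\lambda)$ is holomorphic, real
for real $\lambda$, and even. It is not constant, since otherwise
$F(\lambda\mathbf e,E_0)$ would vanish identically. Hence
\[
E(\lambda)=E_0+\beta\lambda^{2j}+O(\lambda^{2j+2}),\qquad
\beta\in\R\setminus\{0\},\quad j\ge1 .
\]
Take a real $E$ close to $E_0$ with $(E-E_0)/\beta<0$. The equation $E(\lambda)=E$
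has small solutions, and none of them is real. By evenness, one of them has
$0<\Im\lambda<t$. This contradicts \eqref{nozero}.
\end{proof}

We arrive at the main theorem of the paper. By a Cantor set we mean a non-empty
closed nowhere dense subset of $\R$ without isolated points. It may be unbounded.

\begin{thm}\label{thmB}
Let $\cV$ be as in Subsection~\ref{setting}. For all $(B,V)$ in a residual subset of
$\R^3\times\cV$, the spectrum of $H(B,V)$ in $L^2(\R^3)$ is a Cantor set. In
particular, it has infinitely many gaps above any given energy.
\end{thm}

\begin{proof}
We work in the open dense set $B_1\ne0$. Let $I$ run through the bounded open
intervals with rational endpoints. The condition $I\not\subset\spec H(B,V)$ is open
by Lemma~\ref{open} and \eqref{specreg}. It is dense by Proposition~\ref{key}. Hence
the spectrum is nowhere dense on a residual set.

To exclude isolated points, let $I^+$ be the open interval concentric with $I$ and
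twice as long. Consider the condition that either the spectrum misses $\bar I$, or
it has at least two points in $I^+$. The first alternative is open by
Lemma~\ref{open}. The second is open because compactly supported approximate
eigenfunctions of $h_\omega(0)$ persist under small changes of $(B,V)$. The
condition is dense by Lemma~\ref{simple}(2). If it holds for all $I$, the spectrum
has no isolated points.

The last assertion holds because $H(B,V)$ is unbounded above.
\end{proof}

\subsection{Consequences}

The two theorems show that the Bethe--Sommerfeld property is unstable under
arbitrarily small rotations and rescalings of the field.

\begin{corol}
Let $\cV$ be separable. For every $V$ in a residual subset of $\cV$:
\begin{itemize}
\item[(1)] the spectrum of $H(B,V)$ is a Cantor set for a residual set of
$B\in\R^3$;
\item[(2)] it contains a half-line whenever $B_1\ne0$ and $B_2/B_1$ is rational.
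\end{itemize}
\end{corol}

\begin{proof}
Item (1) follows from Theorem~\ref{thmB} and the Kuratowski--Ulam theorem. If
$B_2/B_1=p/q$, then $B$ is parallel to $(q,p,qB_3/B_1)$. This vector belongs to a
lattice of periods of $V$, so Theorem~\ref{thmA} gives (2).
\end{proof}

Finitely many gaps survive any sufficiently small bounded perturbation. This gives a
consequence for potentials which depend on all three variables.

\begin{corol}
Let $N\ge1$, $E\in\R$ and $\varepsilon>0$. For a dense set of fields $B$, there is a
non-empty open set of continuous $\Z^3$-periodic potentials $V$ with
$\|V\|_\infty<\varepsilon$ such that $\spec H(B,V)$ has at least $N$ gaps above $E$.
\end{corol}

\begin{rem}
Theorem~\ref{thmB} is a statement about Baire category. We have not proved it for
every irrational $\theta$, for almost every $\theta$, or for an explicitly given
potential. Nor does it cover generic potentials depending on all three variables.
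Each restriction on $V$ has a definite role. Evenness forces the critical point of
$E(\lambda)$ in Step~4. Independence of $x_3$ leaves only finitely many relevant
terms in Lemma~\ref{dominant}, which is why a minimal slope exists. We expect Cantor
spectra also for generic three-dimensional crystals in generic fields, but this
remains open.
\end{rem}

\end{document}
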